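\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\geh{\mathfrak{g}}
\newcommand\Uqp{U'_q(\geh)}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cO{\mathcal{O}}
\newcommand\cL{\mathcal{L}}
\newcommand\oL{\overline{\mathcal{L}}}
\newcommand\ot{\otimes}
\newcommand\om{\omega}
\newcommand\et[1]{\tilde{e}_{#1}}
\newcommand\ft[1]{\tilde{f}_{#1}}
\newcommand\qbin[2]{\genfrac[]{0pt}{}{#1}{#2}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\End}{End}

\title[Crystal pseudobases of KR modules]{A Short Proof of the Existence of Crystal\\
Pseudobases for Kirillov-Reshetikhin Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

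\begin{document}

\maketitle

\section{Introduction}

Fix a non-twisted affine Lie algebra $\geh$ with Dynkin nodes $I=\{0,1,\ldots,n\}$, and write
$\Uqp$ for its quantized enveloping algebra with the degree operator omitted. For $1\le k\le n$
and $l\ge1$, the Kirillov-Reshetikhin (KR) module $W_l^{(k)}$ is the irreducible
finite-dimensional $\Uqp$-module with Drinfeld polynomials
\[
P_k(t)=\prod_{j=1}^l(1-a^\dagger q_k^{\,l+1-2j}t),\qquad P_i(t)=1\quad(i\ne k).
\]
The constant $a^\dagger$ is chosen so that $W_1^{(k)}$ is the fundamental representation
$W(\varpi_k)$ of Kashiwara \cite{K}.

It was conjectured in \cite{HKOTY} that KR modules have crystal bases. Kashiwara \cite{K} proved
this for $l=1$. For type $D_n^{(1)}$ and arbitrary $l$, crystal pseudobases were constructed by
Kang et al.\ \cite{KMN2} when $k=1,n-1,n$, and by Okado \cite{O} when $2\le k\le n-2$. These
proofs rest on a criterion from \cite{KMN2} which requires two pieces of explicit information.
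One must know, or bound, the decomposition of $W_l^{(k)}$ under the finite type subalgebra. One
must also write down a vector $v$ for each component, and estimate the norms of $v$ and of all
$e_iv$ with $i\ne0$. Okado and Schilling \cite{OS} shortened the first step by quoting the
character formula for KR modules (see \cite{C1,N1}), and carried out the second for all
nonexceptional types. The same criterion underlies the later work on exceptional types
\cite{Na,BS,NS}.

We give a proof that uses neither piece of information, nor the criterion itself.

\begin{theorem} \label{th:main}
Let $\geh$ be of type $D_n^{(1)}$, or of any other non-twisted affine type. Then $W_l^{(k)}$ has
a crystal pseudobase for all $1\le k\le n$ and $l\ge1$.
\end{theorem}

\noindent
This contains the main theorem of \cite{O}. It also covers the nodes of $E_7^{(1)}$, $E_8^{(1)}$
and $F_4^{(1)}$ left open in \cite{NS}; a uniform proof is mentioned as an open problem in
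\cite{JS}. Twisted types are not treated here.

The proof has two steps, and both use the $R$-matrix $R(z)$ of $W_l^{(k)}\ot W_l^{(k)}$ without
computing it. First, $R(1)$ is the identity and $R(z)$ stays invertible for $q_k^2<z\le1$, so it
stays positive. In the limit $z\to q_k^2$ this passes positivity of the invariant form from
$W_l^{(k)}$ to $W_{l+1}^{(k)}$. Positivity gives a crystal lattice. Second, a trace argument
with $R'(1)$ shows that, at $q=0$, the Kashiwara operators generate the whole lattice from the
highest weight vector. The vectors so generated form the pseudobase.

Several ideas are borrowed. The first step is modeled on Tadi\'c's inductive proof of the
unitarity of Speh representations of $p$-adic $GL_n$, which finds them at the ends of
complementary series \cite{T} (see also \cite{Ba}). The degeneration at $z=q_k^2$ is the one
behind the $T$-system \cite{N1}, used for $l=1$ in \cite{O}. The operator $R'(1)$ is the local
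Hamiltonian of the vertex model, whose value at $q=0$ is the energy function of \cite{KMN1}. The
passage from a polarization to a lattice, and the use of integrality to obtain a signed basis,
are from \cite{KMN2}; we include the short arguments. Besides the classification by Drinfeld
polynomials, we quote only Propositions \ref{prop:fund} and \ref{prop:chari}. Neither says
anything about crystals, characters or positivity for $l\ge2$.

\section{Crystal pseudobase and polarization}

\subsection{Crystal pseudobase}

Set $F=\Q(q)$, and let $A\subset F$ be the ring of functions regular at $q=0$. Let $d_i$
($i\in I$) be the coprime positive integers symmetrizing the Cartan matrix, and put
$q_i=q^{d_i}$, $t_i=q^{d_ih_i}$. In type $D_n^{(1)}$ every $d_i$ is $1$. The algebra $U=\Uqp$ is
generated over $F$ by $e_i,f_i,q^h$, and a \emph{monomial} is a product of these generators.
Quantum integers $[m]_i$, binomial coefficients and divided powers have their usual meaning. The
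coproduct is
\[
\Delta e_i=e_i\ot t_i^{-1}+1\ot e_i,\qquad \Delta f_i=f_i\ot1+t_i\ot f_i,\qquad
\Delta q^h=q^h\ot q^h.
\]

All modules are finite-dimensional and integrable. We regard their weights as weights of the
simple Lie algebra $\geh_0$ with nodes $I\setminus\{0\}$. If $\theta$ is the highest root of
$\geh_0$, then on such weights $h_0=-\theta^\vee$ and $s_0=s_\theta$. For a module $X$ and an
invertible scalar $x$, possibly in an extension of $F$, the module $X_x$ is $X$ with $e_0,f_0$
acting as $xe_0,x^{-1}f_0$.

For each $i$, a module is spanned by the vectors $f_i^{(m)}v$, where $v\in\Ker e_i$ is a weight
vector and $0\le m\le\langle h_i,\wt v\rangle$. The Kashiwara operators $\ft{i}$ and $\et{i}$
send this vector to $f_i^{(m+1)}v$ and $f_i^{(m-1)}v$ respectively, with $f_i^{(-1)}=0$.

\begin{definition} \label{def:pseudo}
A crystal pseudobase of a module $M$ is a pair $(L,B)$ with the following properties.
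\begin{itemize}
\item[(1)] $L$ is the $A$-span of a basis of $M$ consisting of weight vectors, and is stable
under all $\et{i},\ft{i}$.
\item[(2)] $B=B'\sqcup(-B')$, where $B'$ is a $\Q$-basis of $L/qL$ consisting of weight vectors.
\item[(3)] $\et{i}$ and $\ft{i}$ map $B$ into $B\cup\{0\}$, and for $b,b'\in B$ the conditions
$\ft{i}b=b'$ and $\et{i}b'=b$ are equivalent.
\end{itemize}
\end{definition}

\subsection{Polarization}

Order $F$ and $\Q(q^{1/2})$ by calling a function positive when its values are positive for all
small real $q>0$. Let $*$ be the $F$-linear anti-involution of $U$ given by
\[
e_i^*=q_i^{-1}t_i^{-1}f_i,\qquad f_i^*=q_i^{-1}t_ie_i,\qquad (q^h)^*=q^h.
\]
A bilinear pairing between two modules is \emph{admissible} if $(av,w)=(v,a^*w)$ for all
$a\in U$. Distinct weight spaces are then orthogonal. A symmetric admissible form on a module is
a \emph{prepolarization}, and it is a \emph{polarization} if it is positive definite. We call
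$(v,v)$ the norm of $v$.

Tensor products always carry the product pairing. It is admissible because $\Delta$ commutes with
$*$. A prepolarization on $X$ is also an admissible pairing between $X_x$ and $X_{x^{-1}}$.

Let $M$ be a module with a polarization. Since a norm might vanish to odd order at $q=0$, we
extend scalars to $\Q(q^{1/2})$. Let $\cO\subset\Q(q^{1/2})$ be the local ring at $q^{1/2}=0$,
and set
\[
\cL=\{v\in M\ot_F\Q(q^{1/2})\mid(v,v)\in\cO\},\qquad \oL=\cL/q^{1/2}\cL.
\]

\begin{lemma} \label{lem:lattice}
\begin{itemize}
\item[(1)] $\cL$ is the $\cO$-span of a basis of weight vectors, and is stable under all
$\et{i},\ft{i}$. The form induces a positive definite form on the $\Q$-vector space $\oL$, where
$\et{i}$ and $\ft{i}$ are mutually adjoint and do not increase norms.
\item[(2)] $\cL\ot\cL$ consists of all vectors of the tensor square whose norm lies in $\cO$.
\item[(3)] Let $p\in\End\oL$ preserve weights and commute with $\et{i},\ft{i}$. Then $p$ lifts to
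some $p_i\in\End_\cO\cL$ that preserves weights and commutes with $e_i,f_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v,v'\in\Ker e_i$ be weight vectors and $0\le m\le r=\langle h_i,\wt v\rangle$. Admissibility
gives
\[
(f_i^{(m)}v,f_i^{(m')}v')=\delta_{mm'}\,q_i^{m(r-m)}\qbin{r}{m}_i(v,v'),
\qquad\text{and}\qquad q_i^{m(r-m)}\qbin{r}{m}_i\in1+qA.
\]
Choose an orthogonal basis $\{v_j\}$ of $\Ker e_i$ consisting of weight vectors, and rescale it
by powers of $q^{1/2}$ so that its norms are units of $\cO$. The nonzero $f_i^{(m)}v_j$ then form
an orthogonal basis of the whole module. Their norms are positive units, with residues depending
only on $j$.

Leading terms cannot cancel in a sum of positive elements. Hence the $\cO$-span of an orthogonal
basis whose norms are positive units is exactly the set of vectors with norm in $\cO$. Applying
this to our basis and to its tensor square gives (1) and (2).

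In (3), $p$ preserves the kernel of $\et{i}$ on $\oL$, which has the classes $\bar v_j$ as a
basis. Write $p\bar v_j=\sum_{j'}c_{jj'}\bar v_{j'}$ and put
$p_i(f_i^{(m)}v_j)=\sum_{j'}c_{jj'}f_i^{(m)}v_{j'}$.
\end{proof}

\subsection{Highest matrix coefficient}

Suppose that a module $X$ has a one-dimensional weight space $X_\lambda$, and that all its
weights lie in $\lambda-\sum_{i\ne0}\Z_{\ge0}\alpha_i$. This holds for KR modules, and is
inherited by the modules $X_x$ and by tensor products. In every such module we write $u$ for a
chosen generator of $X_\lambda$, taking $u\ot u$ in a tensor product. For $a\in U$, let
$\om_X(a)u$ be the component of $au$ in $X_\lambda$.

Exactly one composition factor of $X$ has the weight $\lambda$. It has the same functional
$\om_X$, and we call its Drinfeld polynomials those of $X$. Thus \emph{$\om_X$ depends only on
the Drinfeld polynomials of $X$}. These polynomials are multiplicative under tensor products, and
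passing from $X$ to $X_x$ replaces $P_i(t)$ by $P_i(xt)$ \cite{CP}.

If two such modules $X,Y$ have an admissible pairing with $(u,u)=1$, then
\begin{equation} \label{omega}
(au,bu)=\om_Y(a^*b)=\om_X(b^*a)\qquad(a,b\in U).
\end{equation}

\section{KR modules}

\subsection{Known results}

Fix $k$. Write $W_l=W_l^{(k)}$ and $V=W_1$, and let $W_0$ be the trivial module. Put
\[
Y^l=V_{q_k^{1-l}}\ot V_{q_k^{3-l}}\ot\cdots\ot V_{q_k^{l-1}}.
\]

\begin{proposition} \label{prop:fund}
\begin{itemize}
\item[(1)] $V$ has a polarization with $(u,u)=1$, and $\om_V(a)\in\Z[q,q^{-1}]$ for every
monomial $a$.
\item[(2)] For indeterminates $x,y$ there is a homomorphism $V_x\ot V_y\to V_y\ot V_x$ fixing
$u$. It is a rational function of $x/y$, and its poles other than $0,\infty$ are integral powers
of $q$.
\item[(3)] $W_l$ is the submodule of $Y^l$ generated by $u$.
\end{itemize}
\end{proposition}

Part (1) comes from the global basis of $V$ \cite{K} and from \cite{VV,N2,BN}; these results are
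collected in \cite[Section 2.3]{OS}. In type $D$ the polarization goes back to Koga \cite{Ko}.
Part (2) is in \cite[Section 6]{FM}, applied with a transcendental value of $q$. Part (3) follows
from \cite[Theorem 9.2]{K}, and identifies $W_l$ with the fused module used in \cite{O}.

\begin{proposition} \label{prop:chari}
Let $l\ge1$.
\begin{itemize}
\item[(1)] $(W_l)_{q^m}\ot W_l$ is generated by $u$ for every integer $m$ with $|m|<2d_k$.
\item[(2)] $W_{l+1}\ot W_{l-1}$ is irreducible.
\end{itemize}
\end{proposition}

These are special cases of Chari's cyclicity theorem for tensor products of KR modules, and of
its corollary that such a product is irreducible when all the spectral parameters are equal
\cite[Section 5]{C2} (Theorem 4 and its corollary in the arXiv version). Her coproduct gives
tensor products isomorphic to ours, by a rescaling of the products of weight spaces.

\subsection{Prepolarization and $R$-matrix}

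\begin{lemma} \label{lem:form}
$W_l$ has a nondegenerate prepolarization such that $(u,u)=1$ and $(au,bu)\in\Z[q,q^{-1}]$ for
all monomials $a,b$.
\end{lemma}

\begin{proof}
Let $X$ be $Y^l$ with its factors reversed. Then $X$ and $Y^l$ are admissibly paired, and both
have the Drinfeld polynomials of $W_l$. So $\om=\om_{W_l}$ satisfies $\om(a^*b)=\om(b^*a)$ by
\eqref{omega}. The left side depends on $b$ only through $bu\in W_l$, and the right side depends
on $a$ only through $au\in W_l$. Hence $(au,bu)=\om(a^*b)$ defines a prepolarization on $W_l$.
Its radical is a proper submodule, so it is zero. Integrality follows by computing
$\om=\om_{Y^l}$ from $\om_V$ with the coproduct.
\end{proof}

\begin{lemma} \label{lem:R}
Let $M=W_l$. There is a rational function $R(z)$ with values in $\End(M\ot M)$ such that
$R(x/y):M_x\ot M_y\to M_y\ot M_x$ is a homomorphism fixing $u$. It has the following properties.
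\begin{itemize}
\item[(1)] $g(z)R(z)$ is a Laurent polynomial in $z$, for some product $g(z)$ of factors
$1-q^mz^{\pm1}$ with $m\ge2d_k$.
\item[(2)] $R(1)=1$, $R(z)R(z^{-1})=1$, and $R(z)$ is self-adjoint.
\end{itemize}
\end{lemma}

\begin{proof}
The vector $u$ generates $M\ot M$ by Proposition \ref{prop:chari} (1). Hence it generates
$M_x\ot M_y$ for indeterminates $x,y$. Composing $l^2$ of the maps in Proposition
\ref{prop:fund} (2) gives a homomorphism $Y^l_x\ot Y^l_y\to Y^l_y\ot Y^l_x$ fixing $u$. It
restricts to the required $R(x/y)$, whose poles other than $0,\infty$ are therefore powers of
$q$. At a pole $q^m$, the leading Laurent coefficient is a nonzero homomorphism on $M_{q^m}\ot M$
that kills $u$. So $|m|\ge2d_k$ by Proposition \ref{prop:chari} (1), which proves (1).

Each assertion of (2) compares two homomorphisms that fix the generator $u$. For the last one,
note that $M_x\ot M_{x^{-1}}$ and $M_{x^{-1}}\ot M_x$ are admissibly paired. The adjoint of
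$R(x^2)$ is therefore again a homomorphism from the former to the latter.
\end{proof}

\subsection{Existence of the crystal pseudobase}

The two steps described in the introduction are the following propositions. They are proved in
sections \ref{sec:pos} and \ref{sec:gen}.

\begin{proposition} \label{prop:pos}
The prepolarization of $W_l$ is a polarization.
\end{proposition}

Thus Lemma \ref{lem:lattice} applies to $M=W_l$. Let $S\subset M\cap\cL$ be the set of vectors
obtained from $\pm u$ by repeatedly applying Kashiwara operators. Let $B$ be the set of nonzero
classes in $\oL$ of elements of $S$.

\begin{proposition} \label{prop:gen}
$B$ spans $\oL$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $K=F\cap\Z((q))$, and let $M_K$ be the $K$-span of the vectors $au$ with $a$ a monomial. By
Lemma \ref{lem:form} we have $(M_K,M_K)\subset K$. Nonzero quantum integers are units of $K$, so
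$M_K$ is stable under divided powers.

It is also stable under the Kashiwara operators. Indeed, write a weight vector $v\in M_K$ as
$\sum_{m\le N}f_i^{(m)}v_m$, with weight vectors $v_m\in\Ker e_i$ and $f_i^{(N)}v_N\ne0$. Then
$e_i^{(N)}v$ is $v_N$ times a nonzero quantum binomial coefficient, so $v_N\in M_K$. By induction
on $N$, all the $v_m$ that contribute to $v$ lie in $M_K$.

Hence $S\subset M_K$, and $(b,b')\in\Z$ for $b,b'\in B$. By Lemma \ref{lem:lattice} (1) we have
$0<(b,b)\le1$, so $(b,b)=1$. By the Cauchy-Schwarz inequality, two elements of $B$ are either
orthogonal or equal up to sign. With Proposition \ref{prop:gen}, this shows that
$B=B'\sqcup(-B')$ for an orthonormal basis $B'$ of $\oL$ consisting of weight vectors. By
construction, $\et{i}$ and $\ft{i}$ map $B$ into $B\cup\{0\}$. For $b,b'\in B$, the conditions
$\ft{i}b=b'$ and $\et{i}b'=b$ are both equivalent to $(\ft{i}b,b')=(b,\et{i}b')=1$.

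Finally, lift $B'$ to $S$. By Nakayama's lemma the lifts form an $\cO$-basis of $\cL$. As they
lie in $M$, they also form an $A$-basis of $L=M\cap\cL$. Hence $L/qL=\oL$, and $(L,B)$ is a
crystal pseudobase.
\end{proof}

\section{Proof of Proposition \ref{prop:pos}} \label{sec:pos}

We use induction on $l$. The case $l=1$ is Proposition \ref{prop:fund} (1). Assume that the form
on $M=W_l$ is positive definite. Fix $a\in U$ and put
\[
X(x)=M_x\ot M_{x^{-1}},\qquad \varphi(x)=\om_{X(x)}(a^*a)\in F[x,x^{-1}].
\]
Let $w=au\in X(x)$. Since $R(x^2):X(x)\to X(x^{-1})$ is a homomorphism fixing $u$, we have
\[
(w,R(x^2)w)=(u,R(x^2)a^*au)=\varphi(x).
\]

Give $q$ a real value in $(0,1)$, so small that the finitely many elements of $F$ involved are
defined and the form on $M\ot M$ is positive definite. By Lemma \ref{lem:R}, the operators $R(z)$
for $q_k^2<z\le1$ form a continuous family of invertible self-adjoint operators with $R(1)=1$.
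Their eigenvalues are therefore positive. It follows that $\varphi(x)\ge0$ for $q_k<x\le1$, and
by continuity $\varphi(q_k)\ge0$. As this holds for every small $q$, we have $\varphi(q_k)\ge0$
in $F$.

Now $X(q_k)$ and $Z=W_{l+1}\ot W_{l-1}$ have the same Drinfeld polynomials. In both cases $P_k$
is the product of the factors $1-a^\dagger q_k^jt$, where $j=\pm l$ occur once and
$j=l-2,l-4,\ldots,2-l$ occur twice. By \eqref{omega}, the form on $Z$ thus satisfies
\[
(au,au)=\om_Z(a^*a)=\varphi(q_k)\ge0.
\]
Every vector of $Z$ has the form $au$, by Proposition \ref{prop:chari} (2). Taking the vector
$v\ot u$ gives $(v,v)\ge0$ for all $v\in W_{l+1}$. The form on $W_{l+1}$ is nondegenerate, so it
is positive definite. \qed

\section{Proof of Proposition \ref{prop:gen}} \label{sec:gen}

Let $M=W_l$, with scalars extended to $\Q(q^{1/2})$. Let $h_0$ act on a vector of weight $\nu$ by
$\langle h_0,\nu\rangle$. We consider two weight-preserving operators on $M\ot M$:
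\[
H=R'(1),\qquad D=\tfrac12(h_0\ot1-1\ot h_0).
\]

\begin{lemma} \label{lem:H}
\begin{itemize}
\item[(1)] $H$ preserves $\cL\ot\cL$.
\item[(2)] For every $i\in I$, the operator $H+\delta_{i0}D$ commutes with $\Delta e_i$ and
$\Delta f_i$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Write $N(z)=g(z)R(z)=\sum_jN_jz^j$, and let $w\in\cL\ot\cL$. By Lemma \ref{lem:R} (2),
\[
(N(z)w,N(z^{-1})w)=g(z)g(z^{-1})(w,w).
\]
The constant term in $z$ gives $\sum_j(N_jw,N_jw)\in\cO$. The summands are nonnegative, so each
lies in $\cO$. By Lemma \ref{lem:lattice} (2), every $N_j$ preserves $\cL\ot\cL$. Since
$g(1)\in1+qA$ and $g'(1)\in A$, so does $H=g(1)^{-1}(N'(1)-g'(1))$.

(2) For $i\ne0$, $R(z)$ itself commutes with $\Delta e_i$ and $\Delta f_i$. For $i=0$ we have
\begin{align*}
R(z)(z\,e_0\ot t_0^{-1}+1\ot e_0)&=(e_0\ot t_0^{-1}+z\cdot1\ot e_0)R(z),\\
R(z)(z^{-1}f_0\ot1+t_0\ot f_0)&=(f_0\ot1+z^{-1}t_0\ot f_0)R(z).
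\end{align*}
Differentiating at $z=1$ and using $R(1)=1$, we obtain
\begin{align*}
[H,\Delta e_0]&=1\ot e_0-e_0\ot t_0^{-1}=-[D,\Delta e_0],\\
[H,\Delta f_0]&=f_0\ot1-t_0\ot f_0=-[D,\Delta f_0].\qedhere
\end{align*}
\end{proof}

For a weight-preserving operator $T$ on a space $X$ graded by weights, set
\[
\chi(T)=\sum_\nu\tr(T|X_\nu)\,e^\nu.
\]
If $X$ is a module and $T$ commutes with $e_i$ and $f_i$, then $\chi(T)$ is $s_i$-invariant.
Indeed, for $r=\langle h_i,\nu\rangle\ge0$, the map $f_i^r:X_\nu\to X_{s_i\nu}$ is an isomorphism
commuting with $T$.

Let $p$ be the orthogonal projection of $\oL$ onto the span of $B$. This span is graded by
weights and is stable under the mutually adjoint operators $\et{i},\ft{i}$. Hence $p$ preserves
weights and commutes with all $\et{i},\ft{i}$. For each $i$, choose a lift $p_i$ as in Lemma
\ref{lem:lattice} (3). Reducing $\chi(p_i)$ and $\chi(1-p_i)$ modulo $q^{1/2}$, we see that
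\[
\chi_1=\chi(p)\qquad\text{and}\qquad\chi_2=\chi(1-p)
\]
are invariant under every $s_i$. We must show that $\chi_2=0$.

By Lemma \ref{lem:H}, the operator $(H+\delta_{i0}D)(p_i\ot(1-p_i))$ preserves $\cL\ot\cL$ and
commutes with $\Delta e_i,\Delta f_i$. Reduce it modulo $q^{1/2}$, and write $\bar H$ for the
reduction of $H$. We find that $\psi+\delta_{i0}\eta$ is $s_i$-invariant for every $i\in I$,
where
\[
\psi=\chi\bigl(\bar H(p\ot(1-p))\bigr),\qquad \eta=\chi\bigl(D(p\ot(1-p))\bigr).
\]
The cases $i\ne0$ show that $\psi$ is invariant under the Weyl group of $\geh_0$, and in
particular under $s_0=s_\theta$. The case $i=0$ then gives $s_0\eta=\eta$.

On the other hand, let $\partial_h$ be the derivation $e^\nu\mapsto\langle h,\nu\rangle e^\nu$.
By the definition of $D$,
\[
2\eta=(\partial_{h_0}\chi_1)\chi_2-\chi_1(\partial_{h_0}\chi_2).
\]
Since $s_0$ fixes $\chi_1,\chi_2$ and anticommutes with $\partial_{h_0}$, we have
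$s_0\eta=-\eta$. Hence $\eta=0$. As $\chi_1\ne0$, this says that
$\partial_{h_0}(\chi_2/\chi_1)=0$.

By Weyl group invariance, $\partial_h(\chi_2/\chi_1)=0$ for every $h$ in the orbit of
$h_0=-\theta^\vee$. This orbit spans the Cartan subalgebra of $\geh_0$, so the rational function
$\chi_2/\chi_1$ is constant. The weight of $u$ has multiplicity one in $\oL$, and the class of
$u$ belongs to $B$. This weight therefore occurs in $\chi_1$ and not in $\chi_2$, so the constant
is zero. Thus $\chi_2=0$, and $B$ spans $\oL$. \qed

\end{document}
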